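\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bp}{\mathbf p}
\newcommand{\cl}{\mathfrak c}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The tetrahedral singularity of $\mathbb Z_2$-harmonic spinors]{On the tetrahedral singularity of $\mathbb Z_2$-harmonic spinors and the minimal four-partition of the sphere}
\author{Claude}
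\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a zero of frequency less than one of a $\mathbb Z_2$-harmonic spinor on a three-manifold is either a smooth point of the branching locus, or a vertex at which four $C^{1,\alpha}$ arcs meet at the angles of a regular tetrahedron. The frequency is $\frac12$ in the first case and $0.8257\ldots$ in the second. The same classification shows that the regular tetrahedral partition is the unique spectral minimal $4$-partition of the two-sphere, confirming the candidate of Helffer, Hoffmann-Ostenhof and Terracini.
\end{abstract}
\maketitle

\section{Introduction}

Sequences of solutions to several gauge-theoretic equations degenerate to $\mathbb Z_2$-harmonic spinors or $1$-forms \cite{Tau14,HW15}. The singularities of these objects also model branched minimal hypersurfaces \cite{FMM26} and the junctions of optimal partitions \cite{HHT09,OV24}. This paper determines, in dimension three, every singularity whose vanishing order is smaller than that of an ordinary zero.

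We follow the conventions of Li--Parise--Zhang \cite{LPZ26}. Let $E$ be a real or complex spinor bundle over a connected Riemannian manifold $M$, with Clifford multiplication $\cl$ and Dirac operator $\mathcal D$. All data are smooth. A $\mathbb Z_2$-harmonic spinor is a $W^{1,2}_{\mathrm{loc}}$-section $u$ of $E/\{\pm1\}$ with $\mathcal Du=0$ almost everywhere. Such a section is H\"older continuous. We write $Z_u$ for its zero locus, $\mathcal B_u\subset Z_u$ for the set where it has no continuous local lift to $E$, and $N_u(p,0)$ for its frequency, or vanishing order, at $p\in Z_u$.

The faces of a regular tetrahedron project to four congruent triangles on the unit sphere $S^2$. Let $\Lambda_T$ be their first Dirichlet eigenvalue, and define $\nu_T>0$ by
\[
(\nu_T+1)(\nu_T+2)=\Lambda_T .
\]
Numerically, $\Lambda_T=5.15914\ldots$ \cite{DS20} and $\nu_T=0.8257\ldots$; these values play no role in the proofs. Odd reflection and homogeneous extension of the ground state produce the two-valued harmonic function $\phi_T$ of Taubes--Wu \cite{TW20}. It has degree $\nu_T+1$ and branches along four rays in $\R^3$.

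\begin{maintheorem}\label{thm:structure}
Let $u$ be a nonzero $\mathbb Z_2$-harmonic spinor on a three-manifold, and let $p_0\in Z_u$ satisfy $N_u(p_0,0)<1$. Then $Z_u=\mathcal B_u$ near $p_0$, and one of the following holds.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $N_u(p_0,0)=\frac12$, and $Z_u$ is a smooth curve near $p_0$.
\item $N_u(p_0,0)=\nu_T$, and near $p_0$ the set $Z_u$ consists of four $C^{1,\alpha}$ arcs, for some $\alpha>0$. They are smooth away from $p_0$ and meet there at the pairwise angle $\arccos(-\frac13)$. In suitable orthonormal coordinates the tangent map is $\cl(d\phi_T)s$, with $s\in E_{p_0}$.
\end{enumerate}
\end{maintheorem}

The classification behind this theorem also settles a problem in spectral geometry. Let
\[
\mathfrak L_k(S^2)=\inf\max_{1\leqslant i\leqslant k}\lambda_1(D_i),
\]
where the infimum is over disjoint nonempty open sets $D_1,\dots,D_k\subset S^2$, and $\lambda_1(D_i)$ is the first Dirichlet eigenvalue.

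\begin{maintheorem}\label{thm:partition}
We have $\mathfrak L_4(S^2)=\Lambda_T$. Up to rotations, relabelling and sets of zero capacity, the regular tetrahedral partition is the only minimiser.
\end{maintheorem}

\begin{remark}
The closest earlier work is the following.
\begin{enumerate}
\item (\textit{Regularity of the branching locus}) Taubes \cite{Tau14} bounded the dimension of $Z_u$, and B.~Zhang \cite{Zha17} proved its rectifiability in dimension four. Building on \cite{KW13,Kru14}, Li--Parise--Zhang \cite{LPZ26} proved smoothness at points of frequency $\frac12$, and the smoothness asserted in case (i) is their theorem. Theorem~\ref{thm:structure} shows that in dimension three their conclusion holds whenever the frequency is below $\nu_T$, that this threshold is optimal, and that only one further singularity occurs below frequency one.

\item (\textit{Homogeneous models}) Taubes--Wu \cite{TW20,TW24} constructed symmetric cones and studied the associated eigenvalues as functions of the branch points. Chen--He \cite{CH24} proved that the tetrahedral cone is rigid under deformations; see also \cite{HHS26}. They also found infinitely many four-point configurations which support cones. Our uniqueness statement is global, and assumes neither symmetry nor a bound on the number of rays.

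\item (\textit{Sharpness}) The conclusion of Theorem~\ref{thm:structure} fails at frequency one, where linear spinors with an isolated zero appear. Without a frequency bound, the singular part of the branching locus can be a Cantor set \cite{CH26}.

\item (\textit{Minimal partitions and soap films}) The minimal $2$-partition of $S^2$ consists of hemispheres. Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT10} proved that the minimal $3$-partition consists of three equal lunes, and put forward the tetrahedral partition for $k=4$. To our knowledge this case had remained open, with numerical support from \cite{ER15}. The three partitions are the links of the three cones in Taylor's classification of soap film singularities \cite{Tay76}. For soap films the edges of the link are geodesics from the outset. Here their shape is not known in advance.
\end{enumerate}
\end{remark}

\subsection{Proof strategy}
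The components of a homogeneous spinor of degree $\nu\in(0,1)$ are two-valued eigenfunctions on $S^2$ with eigenvalue $\nu(\nu+1)<2$. We first analyse this part of the spectrum, and then return to spinors.

\textbf{Part I: Spectral rigidity of the regular tetrahedron.}
Four distinct points of $S^2$ determine a flat real line bundle on their complement, with monodromy $-1$ around each point.

\begin{maintheorem}\label{thm:rigidity}
The first eigenvalue of the Laplacian on this bundle has multiplicity at most three. The multiplicity equals three if and only if the points are the vertices of a regular tetrahedron.
\end{maintheorem}

Modulo rotations, the configurations form a five-dimensional space, and a triple eigenvalue imposes five conditions. We count the solutions.
\begin{enumerate}
\item Rotational invariance determines the leading coefficients of the three eigenfunctions at the branch points, up to signs and a constant $c$. It follows that every solution is transversal, with orientation given by the sign of $c$.
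\item We turn the eigenfunctions into eigenspinors with poles, and cancel the poles with holomorphic spinors. Friedrich's inequality then forces $c<0$. Hence all solutions count with the same sign.
\item A characteristic class expresses the signed count in terms of the collinear configurations, and bounds it by two. The regular tetrahedron and its mirror image, with labelled vertices, already account for two solutions.
\end{enumerate}

\textbf{Part II: Tangent models and the branching locus.}
An integral inequality limits the number of rays to four. Theorem~\ref{thm:rigidity} then gives the classification of cones.

\begin{maintheorem}\label{thm:cones}
Let $\Phi$ be a nonzero $\mathbb Z_2$-harmonic spinor for a flat Dirac operator on $\R^3$, homogeneous of degree $\nu\in(0,1)$. Then either $\nu=\frac12$ and $\Phi$ is translation invariant along a line, or $\nu=\nu_T$ and $\Phi=\cl(d\phi_T)s$ for a constant spinor $s$, in suitable orthonormal coordinates.
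\end{maintheorem}

Theorem~\ref{thm:partition} follows by applying this to the differential of the function formed from the ground states of a minimal partition. For Theorem~\ref{thm:structure}, the transversality from Part I gives a power rate of convergence to the tangent cone.

\begin{remark}[Higher dimensions]
In dimension $n\geqslant4$ we obtain the same restriction on frequencies only outside a set of dimension at most $n-4$ (Corollary~\ref{cor:higher}). We do not know whether every homogeneous $\mathbb Z_2$-harmonic spinor of degree less than one depends on at most three variables.
\end{remark}

\subsection{Organisation}
Section~\ref{sec:eigen} contains the basic spectral estimates. Section~\ref{sec:triple} carries out the first two steps above, and Section~\ref{sec:count} proves Theorem~\ref{thm:rigidity}. Sections~\ref{sec:cones}, \ref{sec:partition} and \ref{sec:vertex} prove Theorems~\ref{thm:cones}, \ref{thm:partition} and \ref{thm:structure}, respectively.

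\part{Spectral rigidity of the regular tetrahedron}

\section{Two-valued eigenfunctions on the sphere}\label{sec:eigen}

\subsection{Geometric setting}
Let $p_1,\dots,p_{2k}\in S^2$ be distinct. Let $\mathcal I$ be the flat Euclidean line bundle on their complement with monodromy $-1$ around each point, and let $\mathcal H$ be the space of its sections with finite $W^{1,2}$-norm. By truncation and logarithmic cutoffs, the smooth sections supported away from any given finite set are dense in $\mathcal H$.

Elements of $\mathcal H$ are the odd $W^{1,2}$-functions on the branched double cover $\Sigma\to S^2$. The Dirichlet form on $\mathcal H$ therefore has discrete spectrum $\lambda_1\leqslant\lambda_2\leqslant\cdots$, which is positive if $k\geqslant1$. An eigenfunction has \emph{degree} $\nu\geqslant0$ if its eigenvalue is $\nu(\nu+1)$. We identify it with its $\nu$-homogeneous harmonic extension to $\R^3$.

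Fix a stereographic coordinate $z$, and put $\rho=1+|z|^2$, so that $\Delta=\rho^2\partial_z\partial_{\bar z}$. When using this coordinate we rotate the points so that their coordinates $z_j$ differ from $0$ and $\infty$. Near each $z_j$ we fix a realisation of $w=(z-z_j)^{1/2}$ as a section of $\mathcal I\otimes\C$. By elliptic regularity on $\Sigma$, an eigenfunction $f$ is a smooth odd function of $w$. With $r=|z-z_j|$, it follows that
\begin{equation}\label{eqn:expansion}
f=O(r^{1/2}),\qquad f_z=a_j(f)(z-z_j)^{-1/2}+O(r^{1/2}),
\end{equation}
where the last remainder has gradient $O(r^{-1/2})$. If $a_j(f)\neq0$, exactly one nodal arc ends at $p_j$. We extend $a_j$ complex linearly.

\begin{lemma}\label{lem:derivative}
Let $f\neq0$ be an eigenfunction of degree $\nu>0$, and let $e\in\R^3$ be a unit vector.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\partial_ef=0$, then every $p_j$ equals $\pm e$.
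\item If $a_j(f)=0$ whenever $p_j\neq\pm e$, then $\partial_ef|_{S^2}$ belongs to $\mathcal H$ and solves the eigenvalue equation with eigenvalue $\nu(\nu-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The function $f^2$ on $\R^3$ is invariant along $e$. If $p_j\neq\pm e$, a small translation moves $p_j$ off the branching rays. Thus $f^2=g^2$ near $p_j$ for a nonzero real-analytic function $g$. Then $f/g$ defines a parallel unit section of $\mathcal I$ around $p_j$, which is impossible.

(ii) On $S^2$ we have $\partial_ef=\nu\langle x,e\rangle f+\langle e^\top,\nabla f\rangle$, and the tangential part $e^\top$ vanishes at $\pm e$. By \eqref{eqn:expansion}, this section has finite energy. It is the restriction of a harmonic section which is homogeneous of degree $\nu-1$.
\end{proof}

\subsection{Eigenvalues below two}
Let $V\subset\mathcal H$ be the span of the eigenfunctions with eigenvalue less than $2$. Its dimension is the odd part of the index of the map $\Sigma\to S^2$, in the sense of Montiel--Ros \cite{MR91}.

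\begin{lemma}\label{lem:low}
Let $k\in\{1,2\}$. The map $(a_1,\dots,a_{2k}):V\otimes\C\to\C^{2k}$ is injective, and
\[
1\leqslant\dim V\leqslant k+1 .
\]
\end{lemma}
\begin{proof}
By density, every $\mathcal I$-valued $1$-form $\gamma$ with finite $W^{1,2}$-norm satisfies the Bochner formula
\begin{equation}\label{eqn:bochner}
\|d\gamma\|^2+\|d^*\gamma\|^2=\|\nabla\gamma\|^2+\|\gamma\|^2 .
\end{equation}
Pointwise, $2|\nabla\gamma|^2\geqslant|d\gamma|^2+|d^*\gamma|^2$, with equality if $\gamma$ is dual to a conformal vector field. Hence the left-hand side of \eqref{eqn:bochner} is at least $2\|\gamma\|^2$.

Let $F=f+ig\in V\otimes\C$, and let $\omega$ be a holomorphic $1$-form on $\Sigma$. These forms are odd and form a complex vector space of dimension $k-1$. Suppose that the coefficient of $(z-z_j)^{-1/2}dz$ in $\partial F+\omega$ vanishes for every $j$. Then $\gamma=2\Re(\partial F+\omega)$ has finite $W^{1,2}$-norm. Its Hodge components on $\Sigma$ are $df$, $\pm{*dg}$ and $2\Re\omega$, so
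\[
\|\Delta f\|^2+\|\Delta g\|^2\geqslant2\bigl(\|df\|^2+\|dg\|^2+\|2\Re\omega\|^2\bigr).
\]
Since $f,g\in V$, this forces $F=0$ and $\omega=0$. We obtain the injectivity, and the bound $\dim V+k-1\leqslant2k$.

It remains to show that $\lambda_1<2$. For $k=1$, the bundle is trivial outside a shortest geodesic joining the two points, and this domain strictly contains a hemisphere. For $k=2$, let $X$ be the real or imaginary part of $\prod_j(z-z_j)^{1/2}\partial_z$. This is an $\mathcal I$-valued conformal vector field with finite $W^{1,2}$-norm, so \eqref{eqn:bochner} gives $\|\nabla X\|=\|X\|$. Regarded as an $\R^3$-valued section, $X$ has energy $\|\nabla X\|^2+\|X\|^2=2\|X\|^2$. If $\lambda_1\geqslant2$, its Cartesian components therefore satisfy $\Delta X=-2X$. The normal part of this equation is $\operatorname{div}X=0$. Applying this to both choices of $X$, we find that $X$ is conformal, divergence-free and curl-free. Thus $\nabla X=0$, a contradiction.
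\end{proof}

\begin{example}[The tetrahedral eigenfunction]\label{ex:tetra}
Let $p_1,\dots,p_4$ be the vertices of a regular tetrahedron. Adjacent faces are exchanged by a reflection, and three faces meet at each vertex. The four Dirichlet ground states therefore fit together to form an eigenfunction $\phi_T\in\mathcal H$.

Each face lies strictly inside a lune of angle $2\pi/3$, whose first eigenvalue is $15/4$. The face centred at $-p_4$ strictly contains the cap $\{\langle x,p_4\rangle<-1/\sqrt3\}$, a nodal domain of the spherical harmonic $3\langle x,p_4\rangle^2-1$. Hence
\[
15/4<\Lambda_T<6,\qquad 1/2<\nu_T<1 .
\]
Three nodal arcs end at each vertex, so $a_j(\phi_T)=0$. By Lemma~\ref{lem:derivative}, the derivatives $\partial_1\phi_T,\partial_2\phi_T,\partial_3\phi_T$ are independent eigenfunctions of degree $\nu_T$. By Lemma~\ref{lem:low} they span $V$. In particular $\lambda_1=\lambda_2=\lambda_3=\nu_T(\nu_T+1)$.
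\end{example}

\subsection{Moving the branch points}
Let $\mathcal C=(S^2)^4$. To $\bp=(p_1,\dots,p_4)\in\mathcal C$ we attach the bundle branched at those points which occur an odd number of times. We write $\mathcal H_\bp$ and $\lambda_i(\bp)$ for the corresponding objects. The next two lemmas are standard (\emph{cf.}\ \cite{TW24}).

\begin{lemma}\label{lem:continuity}
The functions $\lambda_i$ are continuous on $\mathcal C$. Suppose that $\bp^m\to\bp$, and let $f_1^m,\dots,f_i^m$ be orthonormal eigenfunctions for the first $i$ eigenvalues at $\bp^m$. Along a subsequence, $f_a^mf_b^m\to f_af_b$ in $L^1(S^2)$, where $f_1,\dots,f_i$ is such a system at $\bp$.
\end{lemma}
\begin{proof}
Outside arbitrarily small discs around the points of $\bp$, the bundles are isomorphic for large $m$, uniquely up to one sign. Density and the min-max principle give $\limsup\lambda_i(\bp^m)\leqslant\lambda_i(\bp)$. The functions $|f^m_a|$ are then bounded in $W^{1,2}(S^2)$, hence in $L^4$, so no $L^2$-mass concentrates in the discs. Their limits away from $\bp$ are thus orthonormal eigenfunctions in $\mathcal H_\bp$. This gives the opposite inequality and the convergence of the products.
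\end{proof}

\begin{lemma}\label{lem:hadamard}
Suppose that the $p_j$ are distinct, and that $f,g$ are real eigenfunctions with the same eigenvalue $\lambda$. Let $f_t,g_t$ be their transports by the flow of a smooth vector field $X=\xi\partial_z+\bar\xi\partial_{\bar z}$. Then
\begin{equation}\label{eqn:hadamard}
\frac d{dt}\Big|_{t=0}\int_{S^2}\bigl(\langle df_t,dg_t\rangle-\lambda f_tg_t\bigr)=8\pi\sum_{j=1}^4\Re\bigl(a_j(f)a_j(g)\xi(z_j)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
By polarisation we may take $f=g$. The derivative is the integral of the divergence of $(|df|^2-\lambda f^2)X-2(Xf)\nabla f$. On the circle $z-z_j=re^{i\theta}$, the flux of this field towards $z_j$ is $4\Re(f_z^2\xi e^{i\theta})\,r\,d\theta$, up to a negligible term. Now use \eqref{eqn:expansion} and let $r\to0$.
\end{proof}

\section{Local structure at a triple configuration}\label{sec:triple}

We call $\bp\in\mathcal C$ \emph{triple} if $\lambda_1(\bp)=\lambda_2(\bp)=\lambda_3(\bp)$. By Lemma~\ref{lem:low}, and since $\lambda_1$ is simple for the trivial bundle, a triple configuration has four distinct points. Moreover $V$ is its first eigenspace, and has dimension three and degree $\nu\in(0,1)$. We fix such a configuration in this section.

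For a polynomial $q$ in the space of polynomials of degree at most $d$, set
\[
q^\dagger(z)=z^d\,\overline{q(-1/\bar z)}.
\]
The value of $d$ will be clear from the context. The Killing fields of $S^2$ correspond to the space $\mathfrak k$ of quadratics $\xi$ with $\xi^\dagger=\xi$. We also put
\[
P(z)=\prod_{j=1}^4(z-z_j),\qquad P^\dagger(z)=\prod_{j=1}^4(1+\bar z_jz),\qquad Q=PP^\dagger .
\]
The roots of $Q$ are the points $z_j$ and their antipodes $z_{j+4}=-1/\bar z_j$.

\subsection{The leading coefficients}
Identities of the kind used here, which come from rotational invariance, also appear in \cite{TW24,CH24}.

\begin{proposition}\label{prop:coefficients}
No two points of $\bp$ are antipodal. There are a real-linear isomorphism $V\to\mathfrak k$, $f\mapsto\xi_f$, and nonzero complex numbers $B_1,\dots,B_4,c$, such that
\begin{equation}\label{eqn:coefficients}
a_j(f)=B_j\,\xi_f(z_j),\qquad B_j^2=\frac c{Q'(z_j)},\qquad 1\leqslant j\leqslant4 .
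\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1: An isotropic subspace.}
For real $f$, define $a_{j+4}(f)=\bar z_j\overline{a_j(f)}$, and extend complex linearly. The left-hand side of \eqref{eqn:hadamard} vanishes for $\xi\in\mathfrak k$, and $\overline{\xi(z_j)}=\bar z_j^2\xi(z_{j+4})$. Since $\mathfrak k$ spans all quadratics over $\C$, we obtain
\[
\sum_{l=1}^8a_l(F)a_l(G)\,z_l^m=0,\qquad F,G\in V\otimes\C,\quad m=0,1,2 .
\]
Let $U\subset\C^8$ be the image of $V\otimes\C$ under $(a_1,\dots,a_8)$. It has dimension three by Lemma~\ref{lem:low}. Put $Z=\operatorname{diag}(z_1,\dots,z_8)$. The identity says that $U+ZU$ is isotropic for the form $\sum x_l^2$, so its dimension is at most four. Therefore $U_1=\{x\in U:Zx\in U\}$ has codimension at most one in $U$, and the map $U_1\to U/U_1$ induced by $Z$ has a nonzero kernel. This gives $B\neq0$ with $B,ZB,Z^2B\in U$. By isotropy,
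\begin{equation}\label{eqn:moments}
\sum_{l=1}^8B_l^2z_l^m=0,\qquad 0\leqslant m\leqslant6 .
\end{equation}

\textbf{Step 2: Excluding antipodal pairs.}
If there are two antipodal pairs, all four points lie on a great circle. The bundle is trivial on the two open hemispheres, and each has just one Neumann eigenvalue below $2$. Neumann bracketing gives $\dim V\leqslant2$, a contradiction.

Suppose that $p_2=-p_1$ is the only antipodal pair. The $z_l$ then take six values, and each of $z_3,z_4,z_7,z_8$ occurs once. By \eqref{eqn:moments} and the Vandermonde determinant, $B_3=B_4=B_7=B_8=0$. Take the real or imaginary part of the element of $V\otimes\C$ corresponding to $B$. This gives $0\neq f\in V$ with $a_3(f)=a_4(f)=0$. As $\nu(\nu-1)<0$, Lemma~\ref{lem:derivative}(ii) with $e=p_1$ gives $\partial_ef=0$. This contradicts Lemma~\ref{lem:derivative}(i).

\textbf{Step 3: The real structure.}
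The eight points $z_l$ are now distinct. The linear system \eqref{eqn:moments} for the numbers $B_l^2$ has a one-dimensional solution space, which by the residue theorem is spanned by $(1/Q'(z_l))_l$. In particular every $B_l$ is nonzero, and $B,ZB,Z^2B$ form a basis of $U$. Hence $a_l(F)=B_lq_F(z_l)$ for an isomorphism $F\mapsto q_F$ from $V\otimes\C$ to the quadratics.

Define a complex-linear endomorphism $S$ of the quadratics by $Sq_f=q_f^\dagger$ for real $f$. The definition of $a_{j+4}$ gives
\[
B_{j+4}\,q_f(z_{j+4})=\bar z_j^3\bar B_j\,q_f^\dagger(z_{j+4}).
\]
Thus the evaluations at $z_5,\dots,z_8$ are eigenvectors of the transpose of $S$. Any three of them are independent, so $S$ is a scalar $\theta$. Since $\dagger$ is an antilinear involution on quadratics, $|\theta|=1$. Put $\xi_f=\theta^{1/2}q_f\in\mathfrak k$, and replace $B$ by $\theta^{-1/2}B$.
\end{proof}

\subsection{The sign of the constant}
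The following inequality is the main point of the proof.

\begin{proposition}\label{prop:sign}
The constant $c$ in \eqref{eqn:coefficients} is real and negative.
\end{proposition}
\begin{proof}
All integrals in this proof are over $\C$, with respect to Lebesgue measure. For sections of $\mathcal I\otimes\C$, write $(\psi,\chi)=\int\rho^{-1}\psi\bar\chi$. Integration by parts gives
\[
\int\rho\,|\chi_{\bar z}|^2=\int\rho^{-1}|(\rho\chi)_z|^2+(\chi,\chi)
\]
for $\chi$ compactly supported in $\C\setminus\{z_j\}$. Using logarithmic cutoffs, we deduce
\begin{equation}\label{eqn:friedrich}
\int\rho\,|\chi_{\bar z}|^2\geqslant(\chi,\chi)
\end{equation}
whenever $\chi$ is smooth away from the $z_j$ and $\rho|\chi|^2$ is bounded. This is Friedrich's inequality \cite{Fri80} on the round sphere.

\textbf{Step 1: Eigenspinors with poles.}
Given $F\in V\otimes\C$ and $\ell=\alpha z+\beta$, put $m=\alpha-\beta\bar z=-\overline{\ell^\dagger}$ and
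\[
\psi=\ell F_z-\frac{\nu m}{\rho}F,\qquad \eta=mF_{\bar z}+\frac{\nu\ell}{\rho}F .
\]
We have $(m/\rho)_{\bar z}=-\ell/\rho^2$, $(\ell/\rho)_z=m/\rho^2$ and $\rho^2F_{z\bar z}=-\nu(\nu+1)F$. Therefore
\begin{equation}\label{eqn:dirac-sphere}
\rho\,\psi_{\bar z}=-\nu\eta,\qquad\rho\,\eta_z=\nu\psi .
\end{equation}
Both $\psi$ and $\eta$ are $O(|z|^{-1})$ at infinity. Extend $f\mapsto\xi_f$ complex linearly, and let $R$ be the cubic $\ell\,\xi_F$. By \eqref{eqn:expansion} and \eqref{eqn:coefficients}, near $z_j$ we have
\begin{equation}\label{eqn:poles}
\begin{aligned}
\psi&=B_jR(z_j)(z-z_j)^{-1/2}+O(r^{1/2}),\\
\eta&=-\overline{B_jR^\dagger(z_j)(z-z_j)^{-1/2}}+O(r^{1/2}).
\end{aligned}
\end{equation}
Every polynomial $R$ of degree at most three can be factored as $\ell\,\xi_F$, and so arises in this way.

\textbf{Step 2: Cancelling the poles.}
For $i\in\{0,1\}$, consider the holomorphic section $\psi_0=z^iP^{-1/2}$, which is $O(|z|^{-1})$ at infinity. Its leading term at $z_j$ is $z_j^i\omega_j(z-z_j)^{-1/2}$, with $\omega_j$ independent of $i$. Let $R_i$ be the cubic determined by
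\[
B_jR_i(z_j)=z_j^i\omega_j,\qquad1\leqslant j\leqslant4,
\]
and let $(\psi,\eta)$ be a corresponding solution of \eqref{eqn:dirac-sphere}. Then $\chi=\psi-\psi_0$ is $O(r^{1/2})$ at each $z_j$. By \eqref{eqn:friedrich}, \eqref{eqn:dirac-sphere} and an integration by parts without boundary terms,
\[
(\chi,\chi)\leqslant\int\rho\,|\chi_{\bar z}|^2=-\nu\int\eta\,(\bar\chi)_z=\nu^2(\psi,\chi).
\]
Since $\nu<1$, the number $(\psi_0,\chi)=(\psi,\chi)-(\chi,\chi)$ is real and nonnegative. Hence
\[
(\psi,\psi_0)=(\psi_0,\psi_0)+(\chi,\psi_0)>0 .
\]
On the other hand, $\nu\rho^{-1}\psi\bar\psi_0=(\eta\bar\psi_0)_z$ away from the $z_j$. Stokes' theorem and \eqref{eqn:poles} give
\[
\nu(\psi,\psi_0)=\pi\sum_{j=1}^4\overline{B_j\omega_jz_j^iR_i^\dagger(z_j)} .
\]
We conclude that
\begin{equation}\label{eqn:positive}
\sum_{j=1}^4B_j\omega_jz_j^iR_i^\dagger(z_j)>0,\qquad i=0,1 .
\end{equation}

\textbf{Step 3: Summing the two inequalities.}
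Set $y_j=\omega_j/(B_jP'(z_j))$. Lagrange interpolation gives
\[
R_i(z)=\sum_{k=1}^4z_k^iy_k\frac{P(z)}{z-z_k},\qquad
R_i^\dagger(z)=-\sum_{k=1}^4\bar z_k^i\bar y_k\frac{P^\dagger(z)}{1+\bar z_kz}.
\]
By \eqref{eqn:coefficients}, $B_j\omega_jP^\dagger(z_j)=B_j^2Q'(z_j)y_j=cy_j$. Thus \eqref{eqn:positive} becomes
\[
-c\sum_{j,k=1}^4\frac{(z_j\bar z_k)^i}{1+z_j\bar z_k}\,y_j\bar y_k>0,\qquad i=0,1 .
\]
The sum of these two inequalities is $-c\,|y_1+y_2+y_3+y_4|^2>0$.
\end{proof}

\subsection{Transversality}
Let $\mathcal X=\mathcal C/SO(3)$. The action is free unless the four points lie on a line through the origin. Away from these collinear configurations, $\mathcal X$ is an oriented five-manifold.

For $\bp'$ near $\bp$, identify $\mathcal H_{\bp'}$ with $\mathcal H_\bp$ by diffeomorphisms of $S^2$ which depend smoothly on $\bp'$. The Dirichlet form and the $L^2$-product then depend smoothly on $\bp'$. Since $\lambda_3<2\leqslant\lambda_4$, the spaces $V_{\bp'}$ admit a smooth $L^2$-orthonormal frame. Let $A(\bp')$ be the matrix of the Dirichlet form in this frame, and let $A^\circ(\bp')\in\Sym^2_0(\R^3)$ be its trace-free part. Restricting to a slice for the $SO(3)$-action, we regard these as functions on a neighbourhood of $[\bp]$ in $\mathcal X$.

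\begin{proposition}\label{prop:transversal}
The map $A^\circ$ is a local diffeomorphism at $[\bp]$. The sign of its Jacobian is the same at all triple configurations.
\end{proposition}
\begin{proof}
Let $\mathcal C^\circ\subset\mathcal C$ consist of the configurations with $p_i\neq\pm p_j$ for $i\neq j$, and $z_j\neq0,\infty$. It is connected, since its complement has codimension two. At any point of $\mathcal C^\circ$, define $J:\C^4\to\Sym^2(\mathfrak k^*)$ by
\[
J(v)(\xi,\xi')=\sum_{j=1}^4\Re\frac{v_j\,\xi(z_j)\xi'(z_j)}{Q'(z_j)} .
\]
The squares of the basis elements $1+z^2$, $i(1-z^2)$, $2iz$ of $\mathfrak k$ sum to zero. Hence $J$ takes values in the space $W$ of forms which are trace-free in this basis. By multiplication of polynomials, $W$ is dual to the five-dimensional space of quartics $q$ with $q^\dagger=q$. If such a quartic vanishes at $z_1,\dots,z_4$, it also vanishes at their antipodes, and is zero. So $J$ maps onto $W$.

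Let $s$ be a sextic with $s^\dagger=s$. The form $s\,dz/Q$ is regular at infinity, and the antipodal map pulls it back to its complex conjugate. Its residues at antipodal points are therefore conjugate, which gives $\sum_{j=1}^4\Re(s(z_j)/Q'(z_j))=0$. Thus $J$ annihilates the infinitesimal rotations $v_j=\xi''(z_j)$, $\xi''\in\mathfrak k$. It induces an isomorphism $T\mathcal X\to W$, whose sign is constant on $\mathcal C^\circ$.

At a triple configuration, Lemma~\ref{lem:hadamard} and \eqref{eqn:coefficients} show that $dA$ is the matrix of $8\pi cJ$ in some basis of $\mathfrak k$. For any basis of $\mathfrak k$, taking the trace-free part of the matrix defines a map $W\to\Sym_0^2(\R^3)$. This is an isomorphism, because $W$ contains no definite form. Its sign is independent of the basis, because the map is unchanged when the basis is negated and $GL_3(\R)/\{\pm1\}$ is connected. The result now follows from Proposition~\ref{prop:sign}.
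\end{proof}

\section{Counting the triple configurations}\label{sec:count}

We count by means of the self-intersection of the locus $\{\lambda_1=\lambda_2\}$. For the topology of such loci in general, see Agrachev \cite{Agr11}.

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
The multiplicity bound is Lemma~\ref{lem:low}. By Example~\ref{ex:tetra}, the labelled regular tetrahedra of the two orientations define two distinct triple points of $\mathcal X$. By Lemma~\ref{lem:continuity} and Proposition~\ref{prop:transversal}, the triple points form a closed discrete subset of the compact space $\mathcal X$. Let $\tau$ be their number. We must show that $\tau\leqslant2$.

\textbf{Step 1: A class in degree four.}
Let $\Omega\subset\mathcal C$ be the open set on which $\lambda_2<\lambda_3$. For $\bp\in\Omega$, take orthonormal eigenfunctions $f_1,f_2$ for $\lambda_1,\lambda_2$, and define
\[
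\mathcal N_\bp=\operatorname{span}\{f_1^2-f_2^2,\ 2f_1f_2\}\subset L^1(S^2),\qquad
\sigma(\bp)=(\lambda_2-\lambda_1)(f_1^2-f_2^2).
\]
These do not depend on the choices. The products $f_1^2,f_1f_2,f_2^2$ are independent: a quadratic relation would factor over $\C$, and by analyticity would give a linear relation between $f_1$ and $f_2$. Thus $\mathcal N_\bp$ is the trace-free symmetric square of $\operatorname{span}\{f_1,f_2\}$. By Lemma~\ref{lem:continuity}, $\mathcal N$ is a continuous $SO(3)$-equivariant plane bundle over $\Omega$, and $\sigma$ is a continuous equivariant section.

Remove from $\mathcal X$ small open balls around the triple points, and small open conical neighbourhoods of the eight collinear orbits. This leaves a compact oriented five-manifold $\mathcal X_0$ with boundary. The objects above descend to an open set $\Omega_0\subset\mathcal X_0$. The zero set of $\sigma$ is
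\[
K=\mathcal X_0\cap\{\lambda_1=\lambda_2\},
\]
which is a compact subset of $\Omega_0$. The bundle $\mathcal N\oplus\mathcal N$ is canonically oriented. Pull back its Thom class by the section $(\sigma,0)$. By excision this gives a class in $H^4(\mathcal X_0,\mathcal X_0\setminus K;\mathbb Z)$, whose image in $H^4(\mathcal X_0;\mathbb Z)$ we call $\Theta$. Then
\begin{equation}\label{eqn:boundary}
\langle\Theta,[\partial\mathcal X_0]\rangle=0 .
\end{equation}

\textbf{Step 2: The collinear orbits.}
Here the four points are distributed between $e$ and $-e$. One orbit has multiplicities $(4,0)$, three have $(2,2)$, and four have $(3,1)$. For the first two types the bundle $\mathcal I$ is trivial and $\lambda_1$ is simple. The corresponding boundary components miss $K$ and contribute zero to \eqref{eqn:boundary}.

For type $(3,1)$, use polar coordinates $(\vartheta,\theta)$ about $e$. By Lemma~\ref{lem:low}, the space $V$ is spanned by the eigenfunctions
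\[
\sqrt{\sin\vartheta}\,\cos(\theta/2),\qquad\sqrt{\sin\vartheta}\,\sin(\theta/2)
\]
of degree $\frac12$. So the orbit lies in $\Omega$, and the stabiliser $SO(2)$ acts with weight one on
\[
\mathcal N_\bp=\operatorname{span}\{\sin\vartheta\cos\theta,\ \sin\vartheta\sin\theta\}.
\]
It acts by scalar multiplication on the normal space $(e^\perp)^4/e^\perp\cong\C^3$ of the orbit. Over a small ball in this normal space, $\mathcal N$ is equivariantly isomorphic to the product bundle with fibre $\mathcal N_\bp$. The boundary component is therefore $\mathbb{CP}^2$, on which $\mathcal N\cong\mathcal O(\pm1)$ and $\Theta=e(\mathcal N)^2$. Each of these four components contributes $\pm1$.

\textbf{Step 3: The triple points.}
By Proposition~\ref{prop:transversal}, we may choose the ball around a triple point so that $A^\circ$ maps its boundary diffeomorphically onto a round sphere $S^4\subset\Sym^2_0(\R^3)$. Under this map, $\mathcal N$ and $\sigma$ become the objects defined in the same way from the two lowest eigenvalues of a trace-free symmetric matrix.

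On $S^4$, the zero set of $\sigma$ consists of the matrices positively proportional to $e\otimes e-\frac13I$, with $|e|=1$. It is a copy of $\mathbb{RP}^2$. Along it, $\mathcal N=\Sym^2_0(e^\perp)$, and $\sigma$ vanishes transversally, as one sees by varying the matrix in the directions $\Sym^2_0(e^\perp)$. Perturb $(\sigma,0)$ to $(\sigma,\sigma')$ with $\sigma'$ generic. Then $\langle\Theta,[S^4]\rangle$ is the signed number of zeros of $\sigma'$ on $\mathbb{RP}^2$, the signs being defined by the orientation of $TS^4=T\mathbb{RP}^2\oplus\mathcal N$. On the double cover $S^2$ this count doubles. There it is, up to sign, the Euler number $4$ of $\Sym^2_0(TS^2)$. Hence $\langle\Theta,[S^4]\rangle=\pm2$.

By Proposition~\ref{prop:transversal}, all triple points contribute to \eqref{eqn:boundary} with the same sign. Together with Step 2, this gives $2\tau\leqslant4$.
\end{proof}

\part{Tangent models and the branching locus}

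\section{Classification of tangent models}\label{sec:cones}

\subsection{Results from the frequency theory}
We use the following facts about a nonzero $\mathbb Z_2$-harmonic spinor $u$. Here $N_u(p,r)$ is the frequency function, and $\mathcal G$ is the distance in $E/\{\pm1\}$.
\begin{enumerate}[label=\textnormal{(F\arabic*)}]
\item \cite[Section 2.5]{LPZ26} For $p\in Z_u$ and almost every small $r$, the function $N(r)=N_u(p,r)$ satisfies
\[
N=\frac{\int_{\partial B_r}\langle u,r\nabla_ru\rangle}{\int_{\partial B_r}|u|^2},\qquad
rN'\geqslant\frac{2\int_{\partial B_r}|r\nabla_ru-Nu|^2}{\int_{\partial B_r}|u|^2}-Cr^2(1+N).
\]
In particular $N_u(\cdot,0)$ is upper semicontinuous. The average $h(r)$ of $|u|^2$ on $\partial B_r$ satisfies $rh'/h=2N+O(r^2)$.

\item \cite[Propositions 2.5, 2.8 and Theorem 2.6]{LPZ26} At a branch point, $N_u(p,0)\geqslant\frac12$, and the blow-ups $u_r=h(r)^{-1/2}u(r\,\cdot)$ satisfy uniform local H\"older bounds. Every sequence of them with $r\to0$ subconverges to a nonzero flat $\mathbb Z_2$-harmonic spinor which is homogeneous of degree $N_u(p,0)$.

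\item \cite[Theorem 1]{LPZ26} Near a branch point of frequency $\frac12$, the set $\mathcal B_u$ is a smooth submanifold of codimension two.
\end{enumerate}
Near a zero which is not a branch point, $u$ lifts to a smooth solution, so the frequency there is a positive integer. Thus every zero of frequency less than one is a branch point.

\subsection{Cones of degree less than one}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
We regard the fibre $E_0$ as a real inner product space.

\textbf{Step 1: Reduction to the sphere.}
Let $q\neq0$ be a zero of $\Phi$. As in the dimension reduction of \cite[Proposition 2.8]{LPZ26}, we have $N_\Phi(q,0)\leqslant\nu<1$, and every tangent map at $q$ is invariant in the direction $q$. Homogeneous solutions in the plane have degree in $\frac12\mathbb Z$, so $N_\Phi(q,0)=\frac12$. By (F3), the cone $Z_\Phi$ consists of finitely many rays. The monodromy around each is $-1$, since otherwise $\Phi$ would have a continuous lift there. Their number is therefore even, say $2k$. The components of $\Phi|_{S^2}$ are eigenfunctions of degree $\nu$ as in Section~\ref{sec:eigen}, and $k\geqslant1$ because $\nu\notin\mathbb Z$.

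\textbf{Step 2: There are at most four rays.}
The estimate in this step is of the type found in \cite{Bar92,FLPP01}. At a point $x\in S^2\setminus Z_\Phi$, take an orthonormal basis $t_1,t_2$ of $T_xS^2$, and let $I=\cl(t_1)\cl(t_2)$. This is an orthogonal complex structure on $E_0$. Since $\partial_r\Phi=\nu\Phi$ on $S^2$, the Dirac equation reads
\[
\partial_{t_1}\Phi-I\partial_{t_2}\Phi=\nu\,\cl(t_1)\cl(x)\Phi .
\]
The right-hand side has length $\nu|\Phi|$, and is orthogonal to $\Phi$ and $I\Phi$. Decompose the tangential derivative $d\Phi$ along $\operatorname{span}\{\Phi,I\Phi\}$ and its orthogonal complement. The first part has squared norm $2|d|\Phi||^2$, and the second has squared norm at least $\frac12\nu^2|\Phi|^2$. Hence, on $S^2\setminus Z_\Phi$,
\[
\Delta\log|\Phi|=\frac{|d\Phi|^2-2|d|\Phi||^2}{|\Phi|^2}-\nu(\nu+1)\geqslant-\frac{\nu^2+2\nu}2 .
\]
As $\log|\Phi|$ is bounded above, the inequality extends to $S^2$ in the sense of measures. By \eqref{eqn:expansion}, $|\Phi|=O(r^{1/2})$ at each branch point, so $\Delta\log|\Phi|$ has an atom of mass at least $\pi$ there. Its total mass is zero. Thus
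\[
k\leqslant\nu^2+2\nu<3 .
\]

\textbf{Step 3: Values in a plane.}
The operator $\varpi=\cl(e_1)\cl(e_2)\cl(e_3)$ is an orthogonal involution which commutes with $\cl$, and the operators $-\varpi\cl(e_a)$ satisfy the quaternion relations. So $E_0$ is a left $\mathbb H$-module, and the Dirac equation takes the form $\sum e_a\partial_a\Phi=0$, with $\R^3=\operatorname{Im}\mathbb H$.

Suppose that the components of $\Phi$ span a space of dimension at most two. Then $\Phi=f_1s_1+f_2s_2$ with $s_1,s_2$ orthonormal, and $(\nabla f_1)s_1+(\nabla f_2)s_2=0$. Evaluating at a point where $d\Phi\neq0$ shows that $s_2=es_1$ for a unit quaternion $e$, which is imaginary because $s_1\perp s_2$. Therefore $\nabla f_1=-(\nabla f_2)e$ and $\nabla f_2=(\nabla f_1)e$ everywhere. Taking real parts gives $\partial_e\Phi=0$. Then $\Phi$ is a planar solution, and $\nu=\frac12$.

\textbf{Step 4: The remaining case.}
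Otherwise there are three independent eigenfunctions of degree $\nu$. By Step 2 and Lemma~\ref{lem:low}, we have $k=2$ and the configuration is triple. Theorem~\ref{thm:rigidity} shows that it is a regular tetrahedron. By Example~\ref{ex:tetra}, $\nu=\nu_T$ and $\Phi=\sum_a\partial_a\phi_T\,s_a$ with $s_a\in E_0$.

We claim that
\begin{equation}\label{eqn:hessians}
\text{the values of $\nabla^2\phi_T$ span $\Sym_0^2(\R^3)$.}
\end{equation}
Let $q\in\Sym^2_0(\R^3)$ be orthogonal to all of them. Exactly three nodal arcs end at $p_j$, so the leading term of $\phi_T$ along the corresponding ray is $\Re(b_j\zeta^{3/2})$, where $b_j\neq0$ and $\zeta$ is a complex coordinate on $p_j^\perp$. The vanishing of the term of order $|\zeta|^{-1/2}$ in $\langle q,\nabla^2\phi_T\rangle$ says that the form $q$ restricts to a multiple of the metric on $p_j^\perp$. The four multiples agree, since the planes intersect. A quadratic form which vanishes on four distinct planes is zero. So $q$ is scalar, and hence zero.

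The Dirac equation is $\sum_{a,b}\partial_a\partial_b\phi_T\,\cl(e_b)s_a=0$. By \eqref{eqn:hessians} it gives $\cl(e_1)s_1=\cl(e_2)s_2=\cl(e_3)s_3$. Therefore $s_a=\cl(e_a)s$ for some $s\in E_0$. Conversely, $\cl(d\phi_T)s$ is a $\mathbb Z_2$-harmonic spinor for every $s$, because $\phi_T$ is harmonic.
\end{proof}

\begin{corollary}\label{cor:higher}
Let $u$ be a nonzero $\mathbb Z_2$-harmonic spinor in dimension $n\geqslant4$. Outside a set of Hausdorff dimension at most $n-4$, every zero of $u$ has frequency in $\{\frac12,\nu_T\}\cup[1,\infty)$.
\end{corollary}
\begin{proof}
By Almgren's stratification (see \cite{Whi97,KW13}), outside a set of dimension at most $n-4$ every branch point has a tangent map which is invariant along an $(n-3)$-plane. Such a map is a homogeneous $\mathbb Z_2$-harmonic spinor on $\R^3$, so Theorem~\ref{thm:cones} applies.
\end{proof}

\section{The minimal four-partition of the sphere}\label{sec:partition}

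We first state the classification for functions. The number of branch points is arbitrary.

\begin{proposition}\label{prop:scalar}
Let $\phi\neq0$ be a two-valued eigenfunction on $S^2$ with eigenvalue in $(2,6)$, and suppose that $a_j(\phi)=0$ at every branch point. Up to a rotation and a constant factor, $\phi$ is either $\Re(x_1+ix_2)^{3/2}$ or $\phi_T$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:derivative}(ii), $\cl(d\phi)s$ is a homogeneous $\mathbb Z_2$-harmonic spinor of degree in $(0,1)$, for any constant spinor $s\neq0$. We apply Theorem~\ref{thm:cones}. In the first case $d\phi$ is invariant along some direction $e$. Then $\partial_e\phi$ is locally constant and homogeneous of degree $\frac12$, hence zero. So $\phi$ is a planar solution of degree $\frac32$.

In the second case $\nabla\phi=L\nabla\phi_T$ for a constant matrix $L$. By \eqref{eqn:hessians}, $Lq$ is symmetric for every $q\in\Sym_0^2(\R^3)$. Taking $q$ diagonal shows that $L$ is diagonal. This holds in every orthonormal basis, so $L$ is scalar.
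\end{proof}

We use the regularity theorem for minimal partitions, proved in \cite{HHT09} and stated for the sphere in \cite{HHT10}; see also \cite{HH13}. Minimal $k$-partitions exist, and each agrees up to sets of zero capacity with one that has the following properties.
\begin{itemize}
\item The $D_i$ are connected, and $\lambda_1(D_i)=\mathfrak L_k(S^2)$ for all $i$.
\item The complement of $\bigcup D_i$ is a finite graph with smooth edges. Each edge separates two different domains, and each vertex has valence at least three.
\item The positive ground states $u_i$ of the $D_i$ can be normalised so that $u_i-u_j$ solves the eigenvalue equation across every edge shared by $D_i$ and $D_j$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Take such a minimal $4$-partition. One of its domains has area at most $\pi$, so the spherical Faber--Krahn inequality gives $\mathfrak L_4(S^2)>2$. By Example~\ref{ex:tetra}, $\mathfrak L_4(S^2)\leqslant\Lambda_T<6$.

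Changing sign across every edge, we assemble the $u_i$ into a two-valued eigenfunction $\phi$ of finite energy. Its branch points are the vertices of odd valence, and its nodal domains are the four sets $D_i$. At least three nodal arcs end at each branch point, so $a_j(\phi)=0$. Proposition~\ref{prop:scalar} applies. Since $\Re(x_1+ix_2)^{3/2}$ has only three nodal domains, $\phi$ is a multiple of a rotation of $\phi_T$.
\end{proof}

\section{Regularity at a tetrahedral vertex}\label{sec:vertex}

\subsection{A quadratic inequality on the link}
Write the flat Dirac operator as $\cl(x/r)(\partial_r-\Gamma/r)$, where $\Gamma=\cl(x)\sum_{i=1}^2\cl(t_i)\partial_{t_i}$ acts on $S^2$. This operator is symmetric and satisfies $\Gamma^2+\Gamma=-\Delta$. By density,
\begin{equation}\label{eqn:link}
\langle d\psi,d\chi\rangle=\langle\Gamma\psi,\Gamma\chi\rangle+\langle\Gamma\psi,\chi\rangle,\qquad\psi,\chi\in\mathcal H_\bp\otimes E_0 .
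\end{equation}
In this section, products and norms of sections are those of $L^2(S^2)$.

\begin{lemma}\label{lem:lojasiewicz}
There are $\varepsilon_0,C>0$ with the following property. Let $\bp$ lie within $\varepsilon_0$ of a regular tetrahedron, and let $\psi\in\mathcal H_\bp\otimes E_0$ have $\|\psi\|=1$. Put $\mu=\langle\Gamma\psi,\psi\rangle$ and $\varepsilon=\|\Gamma\psi-\mu\psi\|$. If $\varepsilon+|\mu-\nu_T|\leqslant\varepsilon_0$, then
\[
|\mu-\nu_T|\leqslant C\varepsilon^2 .
\]
\end{lemma}
\begin{proof}
After a rotation, $\bp$ lies in the slice through a regular tetrahedron $\bp^0$, at distance $d\leqslant C\varepsilon_0$ from it. By tetrahedral symmetry, the $\partial_a\phi_T$ are orthogonal and have equal norms. Choose the frame $f_1,f_2,f_3$ defining $A(\bp)$ so that at $\bp^0$ it is a common multiple of them. Write $\psi=\sum f_as_a+\psi^\perp$, with $\psi^\perp$ orthogonal to $V_\bp\otimes E_0$, and let $G$ be the Gram matrix of the vectors $s_a\in E_0$. By \eqref{eqn:link},
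\[
\langle d\psi,d\chi\rangle-\mu(\mu+1)\langle\psi,\chi\rangle=\langle(\Gamma-\mu)\psi,(\Gamma+\mu+1)\chi\rangle=O(\varepsilon\|\chi\|_{W^{1,2}}).
\]
We test with $\psi^\perp$, using $\lambda_4\geqslant2$, and with elements of $V_\bp\otimes E_0$. This gives
\begin{equation}\label{eqn:approx}
\|\psi^\perp\|_{W^{1,2}}\leqslant C\varepsilon,\qquad\bigl|(A(\bp)-\mu(\mu+1)I)\,G\bigr|\leqslant C\varepsilon .
\end{equation}

In particular $\operatorname{tr}G=1+O(\varepsilon^2)$ and $\|(\Gamma-\mu)\sum f_as_a\|\leqslant C\varepsilon$. Replacing $\bp$ by $\bp^0$ and $\mu$ by $\nu_T$ changes the last norm by $O(d+|\mu-\nu_T|)$. By Step 4 in the proof of Theorem~\ref{thm:cones}, the kernel of the resulting linear map on $E_0^3$ consists of the triples $(\cl(e_a)s)_a$. These have scalar Gram matrix, so
\[
G=\tfrac13I+O(\varepsilon+d+|\mu-\nu_T|).
\]
Thus $G$ is uniformly invertible, and \eqref{eqn:approx} gives $A(\bp)=\mu(\mu+1)I+O(\varepsilon)$. Proposition~\ref{prop:transversal} now yields $d\leqslant C\varepsilon$, and then $|\mu-\nu_T|\leqslant C\varepsilon$.

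The smooth function $\operatorname{tr}A=\lambda_1+\lambda_2+\lambda_3$ is invariant under rotations and permutations of the points. The threefold symmetry about each vertex shows that it is critical at $\bp^0$. With $\lambda_T=\nu_T(\nu_T+1)$, we therefore have
\[
A(\bp)-\lambda_TI=O(\varepsilon),\qquad\operatorname{tr}(A(\bp)-\lambda_TI)=O(\varepsilon^2),\qquad G-\tfrac13I=O(\varepsilon).
\]
Using \eqref{eqn:link} once more, we conclude that
\[
\mu(\mu+1)+\varepsilon^2=\|d\psi\|^2=\operatorname{tr}(A(\bp)G)+O(\varepsilon^2)=\lambda_T+O(\varepsilon^2).\qedhere
\]
\end{proof}

\subsection{Decay and conclusion}
Besides (F1)--(F3), we need the quantitative form of the regularity theorem which is given by the iteration in \cite[Sections 4.2--4.3]{LPZ26}. In dimension three it reads as follows.
\begin{enumerate}[label=\textnormal{(F\arabic*)},start=4]
\item Fix $\beta\in(0,1)$ and a compact family of nonzero frequency-$\frac12$ models. There are $\varepsilon_1,c_1,C>0$ such that the following holds. Suppose that $q\in\mathcal B_u$, and that a constant multiple $\tilde u$ of $u$ satisfies
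\[
t^{-4}\int_{B_t(q)}\mathcal G(\tilde u,\Psi)^2+t^2\leqslant\varepsilon^2\leqslant\varepsilon_1^2
\]
for a model $\Psi$ of the family, centred at $q$. Then the branch points in $B_{c_1t}(q)$ have frequency $\frac12$ and form a single graph over the spine of $\Psi$. Its slope is at most $C\varepsilon$, and has $C^{0,\beta}$-seminorm at most $C\varepsilon t^{-\beta}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By upper semicontinuity, all zeros near $p_0$ have frequency less than one, so they are branch points. By (F2) and Theorem~\ref{thm:cones}, $N_u(p_0,0)$ is $\frac12$ or $\nu_T$. The first case is (F3). Assume the second, and work in geodesic coordinates and the radial gauge at $p_0$.

\textbf{Step 1: Four strands.}
As $r\to0$, the blow-ups $u_r$ approach the compact family of normalised tetrahedral cones, uniformly on $B_4$. Such a cone $\Phi$ vanishes only on its four rays. On a ball of small radius $\kappa$, centred on a ray at distance comparable to one from the origin, it differs from a frequency-$\frac12$ model by $O(\kappa^{3/2})$. These models form a compact family of nonzero maps.

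Fix $\kappa$ small. For small $r$, the zeros of $u_r$ in $B_2\setminus B_{1/2}$ lie close to the rays. Moreover $u_r$ has monodromy $-1$ on small circles around the rays, so it has zeros close to each point of the rays in this annulus. By (F4) and (F3), its zero set there consists of four smooth graphs over the rays, with small slope and uniformly bounded $C^{1,\beta}$-norm. Hence, near $p_0$, the set $Z_u\setminus\{p_0\}$ consists of four smooth curves transverse to the spheres $\partial B_r$. They cut out a configuration $\bp(r)$ whose distance to the regular tetrahedra tends to zero.

\textbf{Step 2: Decay of the frequency.}
On the unit sphere, define
\[
\psi_r=\frac{u(r\,\cdot)}{\|u(r\,\cdot)\|},\qquad v_r=\frac{r\partial_ru(r\,\cdot)}{\|u(r\,\cdot)\|},\qquad\delta(r)=\|v_r-N(r)\psi_r\| .
\]
For almost every $r$ we have $\psi_r\in\mathcal H_{\bp(r)}\otimes E_0$. The operator $\mathcal D$ differs from the flat operator by terms of size $O(r^2|du|+r|u|)$, and $\|d\psi_r\|\leqslant\|\Gamma\psi_r\|+1$ by \eqref{eqn:link}. Together with (F1), this gives
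\[
\|v_r-\Gamma\psi_r\|+|N(r)-\langle\Gamma\psi_r,\psi_r\rangle|\leqslant Cr^2(1+\delta),\qquad rN'\geqslant\delta^2-Cr^2 .
\]
If $\delta$ is small, Lemma~\ref{lem:lojasiewicz} implies
\[
N(r)-\nu_T\leqslant C(\delta^2+r^2).
\]
If $\delta$ is not small, the same inequality holds because $N$ is bounded. So $rN'\geqslant2\gamma(N-\nu_T)-Cr^2$ for some $\gamma\in(0,\frac12)$. Integrating, and using $N\geqslant\nu_T-Cr^2$, we obtain
\[
|N(r)-\nu_T|+\int_0^r\delta(t)^2\,\frac{dt}t\leqslant Cr^{2\gamma}.
\]
The section $r\partial_r\psi_r=v_r-\langle v_r,\psi_r\rangle\psi_r$ has norm at most $\delta(r)$. We apply Cauchy--Schwarz on dyadic intervals and sum. It follows that $\psi_r$ converges, at rate $r^\gamma$, in the $L^2$-distance defined by $\mathcal G$. By (F1), the blow-ups $u_r$ then converge at the same rate in $L^2(B_3\setminus B_{1/3})$ to a single cone $\Phi=\cl(d\phi_T)s$. Interpolating with the H\"older bounds in (F2) and decreasing $\gamma$, we get
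\begin{equation}\label{eqn:decay}
\sup_{B_2\setminus B_{1/2}}\mathcal G(u_r,\Phi)\leqslant Cr^\gamma .
\end{equation}

\textbf{Step 3: The tangent directions.}
Let $q\in S^2$ be a zero of $u_r$. Near its rays, $|\Phi|$ is comparable to the square root of the distance to them. So \eqref{eqn:decay} places $q$ within $Cr^{2\gamma}$ of a ray. On $B_\kappa(q)$ with $\kappa=r^\gamma$, the spinor $u_r$ differs by $O(r^\gamma+\kappa^{3/2})$ from a frequency-$\frac12$ model whose spine passes through $q$ and is parallel to that ray. After division by $\kappa^{1/2}$, this error is $O(r^{\gamma/2})$. By (F4), the tangent line of the strand at distance $r$ from $p_0$ is within $Cr^{\gamma/2}$ of the direction of the ray.

Together with the scale-invariant $C^{1,\beta}$-bounds of Step 1, this shows that the tangent line is H\"older continuous up to $p_0$. The four strands are therefore $C^{1,\alpha}$ arcs, tangent at $p_0$ to the four rays of $\Phi$.
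\end{proof}

\end{document}
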